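# Sharp laws for the arrest of collapse in the damped nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional focusing quintic NLS equation with a quintic damping of size $\delta$, for even initial conditions with negative Hamiltonian and mass slightly above the critical one. We prove that the dissipated mass is asymptotic to $\sqrt3\,\pi^5/(128\log^2\delta)$ as $\delta\to0$. The logarithm of the maximal intensity is asymptotic to $\pi^5/(288\,\delta|\log\delta|^3)$. The arrest of the collapse is governed by an Airy function. Afterwards the core keeps the universal profile for all time and expands with a velocity that we determine. In this class of data, the results replace numerically fitted power laws by exact asymptotics and give a quantitative form of the conjectured instantaneous radiation of the critical mass.

## 1. Introduction

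The critical nonlinear Schrödinger equation (NLS)
$$i\psi_t+\Delta\psi+|\psi|^{4/d}\psi=0,\qquad x\in\mathbb R^d,\tag{1}$$
is a basic model of self-focusing in optics and in Bose–Einstein condensates [5]. Its $H^1$ solutions are global when their mass is below a critical value $M_c$ [17], and they may collapse otherwise. Formal arguments [2, 8] predicted that, slightly above this threshold, a core of mass $M_c$ contracts with a universal profile at the log-log rate. This was proved by Perelman [14] for a class of one-dimensional data, and by Merle and Raphaël [10–12] for data with negative Hamiltonian.

Nonlinear damping removes the singularity [1]. The way it does so has been studied mainly through the formal modulation theory of Fibich and Papanicolaou [4, 7]. With this theory, Fibich and Klein [6] predicted that the core re-expands with a velocity that diverges as the damping vanishes. Heuristic arguments for a logarithmically small absorption of mass go back to [2]. Recent simulations of a fractional model also indicate that a single collapse dissipates a vanishing mass [16]. We know of no previous proof of a sharp law for the dissipation, the amplitude or the velocity.

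In this work we consider
$$i\psi_t+\psi_{xx}+(1+i\delta)|\psi|^4\psi=0,\qquad x\in\mathbb R,\quad 0<\delta\ll1.\tag{2}$$
Escorcia and Mailybaev [3] simulated (2) on a periodic domain. They fitted the dissipated mass by $\delta^{0.49}$ and the logarithm of the maximal intensity by $\delta^{-0.41}$, the latter in conflict with the predicted exponent $-1$. They also observed that the universal profile survives the collapse, and conjectured that on the line the critical mass is radiated instantly as $\delta\to0$.

To state our result, write
$$M=\int|\psi|^2,\qquad H=\int|\psi_x|^2-\frac13\int|\psi|^6,\qquad R(\xi)=\frac{3^{1/4}}{\cosh^{1/2}(2\xi)},\qquad M_c=M(R).$$
For $V>0$, the undamped equation has the expanding solution
$$S_V(x,t)=\frac1{\sqrt{Vt}}\,R\Big(\frac{x}{Vt}\Big)\exp\Big(\frac{ix^2}{4t}-\frac{i}{V^2t}\Big),\qquad t>0.\tag{3}$$
Let $z_0\approx-2.338$ and $z_1\approx-1.019$ be the largest zeros of the Airy function $\mathrm{Ai}$ and of $\mathrm{Ai}'$.

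**Theorem.** *There is $\alpha>0$ with the following property. Let $\psi_0\in H^1(\mathbb R)$ be even, with $H(\psi_0)<0$ and $M(\psi_0)<M_c+\alpha$. Let $T_c$ be the blowup time of the undamped solution, let $\psi$ solve (2) with $\psi(0)=\psi_0$, and put $\ell=\log(1/\delta)$. The following hold as $\delta\to0^+$.*

*(i) The total dissipated mass is*
$$\Delta M:=M(\psi_0)-\lim_{t\to\infty}M(\psi(t))=\frac{\sqrt3\,\pi^5}{128\,\ell^2}\Big(1+O\Big(\frac{\log\ell}{\ell}\Big)\Big).\tag{4}$$

*(ii) The maximal intensity $|\psi|^2_{\max}=\sup_{x\in\mathbb R,\,t\ge0}|\psi|^2$ satisfies*
$$\log|\psi|^2_{\max}=\frac{\pi^5}{288\,\delta\,\ell^3}\Big(1+O\Big(\frac{\log\ell}{\ell}\Big)\Big).\tag{5}$$

*(iii) There are times $t_\delta\to T_c$, phases $\gamma_\delta$, velocities $V_\delta$, and global solutions $w_\delta$ of the undamped equation with $M(w_\delta)\to M(\psi_0)-M_c$, such that*
$$\sup_{t\ge t_\delta+V_\delta^{-2}}\big\|\psi(t)-e^{i\gamma_\delta}S_{V_\delta}(t-t_\delta)-w_\delta(t)\big\|_{L^2}\to0,\tag{6}$$
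$$V_\delta=\frac{\mathrm{Ai}'(z_0)}{\sqrt3\,\mathrm{Ai}(z_1)}\Big(\frac{192\,\delta}{\pi^2}\Big)^{1/3}|\psi|^2_{\max}\,\big(1+o(1)\big).\tag{7}$$

The leading terms do not depend on $\psi_0$. The periodic initial condition used in [3], whose mass is 46% above $M_c$, is outside our hypotheses.

The proof uses the decomposition, the local virial estimate and the local-mass Lyapunov method of Merle and Raphaël [10–12]. Their estimates treat the rescaled Hamiltonian as a small error, whereas here it drives the dynamics. We therefore derive versions that keep it exactly. We also obtain the tunneling rate, up to a polynomial factor, by a short duality argument.

The paper is organized as follows. Section 2 collects the known facts that we use, and Section 3 recalls the formal theory. Section 4 develops the method. Section 5 treats the collapse, Section 6 its arrest, and Section 7 the subsequent expansion. Section 8 contains comments.

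## 2. Model and its basic properties

Write $f(\psi)=|\psi|^4\psi$, $\langle g_1,g_2\rangle=\operatorname{Re}\int g_1\bar g_2$ and $\Lambda=\frac12+\xi\partial_\xi$. For a complex function $w$, write $w=w_1+iw_2$.

Equation (2) is locally well posed in $H^1$, and its solutions depend continuously on $\delta\ge0$. It is invariant under parity, phase shifts and dilations. One has
$$\frac{dM}{dt}=-2\delta\int|\psi|^6,\qquad \frac{dH}{dt}=2\delta K(\psi),\qquad K(\psi)=\langle\psi_{xx}+f(\psi),f(\psi)\rangle,\tag{8}$$
where $K$ is defined on $H^1$ through an integration by parts. By the Strichartz estimates, $\|\psi_x\|_{L^2}$ grows on any time interval by a factor that depends only on $\|\psi\|_{L^6_{x,t}}$. Hence (8) gives global existence for $\delta>0$.

The ground state solves $R''-R+R^5=0$. We shall need the constants
$$\mu=\int R^6=K(R)=\frac{3\sqrt3\,\pi}4,\qquad N=\frac14\int\xi^2R^2=\frac{\sqrt3\,\pi^3}{128},\qquad c_d=\frac{2\mu}N=\frac{192}{\pi^2}.\tag{9}$$
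Also $H(R)=0$, $\|R'\|_{L^2}^2=\mu/3>1$ and $H(S_V)=NV^2$.

Put $\mathcal E(w)=\int(|w'|^2+|w|^2e^{-|\xi|})$. We use repeatedly the elementary bounds
$$|w(\xi)|^2\le C(1+|\xi|)\,\mathcal E(w),\qquad \int|w|^6\le C\|w\|_{L^2}^4\,\mathcal E(w).\tag{10}$$
Let $\mathcal L_+=-\partial_\xi^2+1-5R^4$ and $\mathcal L_-=-\partial_\xi^2+1-R^4$. Then $\mathcal L_+\Lambda R=-2R$, and $\mathcal L_+$ has no even kernel. We quote four results, restricted to even functions.

**(A) Variational stability** [10, 19]. Suppose $\|g_n'\|_{L^2}=\|R'\|_{L^2}$, $\limsup M(g_n)\le M_c$ and $\limsup H(g_n)\le0$. Then $e^{i\gamma_n}g_n\to R$ in $H^1$ for some phases $\gamma_n$.

**(B) Coercivity** [18]. For all even $w\in H^1$,
$$\langle\mathcal L_+w_1,w_1\rangle+\langle\mathcal L_-w_2,w_2\rangle\ge c\|w\|_{H^1}^2-C\big(\langle w,R\rangle^2+\langle w,\xi^2R\rangle^2+\langle w,i\Lambda^2R\rangle^2\big).$$
The last direction is admissible because $\mathcal L_-\ge0$ has kernel spanned by $R$, and $\langle R,\Lambda^2R\rangle\ne0$.

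**(C) Spectral property**, proved in one dimension in [10]. If $w$ is even and orthogonal to $R$, $\Lambda R$, $i\Lambda R$ and $i\Lambda^2R$, then
$$\mathcal H(w):=\int|w'|^2+\int\xi R^3R'\,(10w_1^2+2w_2^2)\ge c\,\mathcal E(w).$$
The exponential weight in [10] is different, but it gives an equivalent norm by (10).

**(D) Minimal mass blowup** [9, 17]. An even $H^1$ solution of the undamped equation with $M\le M_c$ that blows up backward in time at $t_*$ equals $e^{i\gamma}S_V(t-t_*)$ for some $\gamma$ and $V$.

## 3. Adiabatic theory of blowup

This section is formal and only explains the plan. Modulation theory [4, 7] approximates the core by $L^{-1/2}R(x/L)\exp\big(i\tau+iL_tx^2/(4L)\big)$, where $\tau_t=L^{-2}$. In terms of $b=-LL_t$, the reduced system is
$$\frac{L_\tau}L=-b,\qquad b_\tau+b^2=\beta,\qquad \beta_\tau=-\nu(\beta)-c_d\delta.\tag{11}$$
Here $\nu(\beta)$ is the tunneling rate, proportional to $e^{-\pi/\sqrt\beta}$ for $\beta>0$.

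Tunneling dominates until $\nu\approx\delta$, that is, until $b\approx\pi/\ell$. Then damping takes over and $\beta\approx b^2$ decreases linearly. This stage absorbs the mass $N\pi^2/\ell^2$ and increases $\log(1/L)$ by $2\pi^3/(3c_d\delta\ell^3)$, which are the values in (4) and (5). When $b$ is of order $\delta^{1/3}$, the term $b_\tau$ matters and the collapse is reversed. We justify each of these stages for equation (2).

## 4. Analytical method

Below, $c$ and $C$ are positive absolute constants unless a dependence is indicated, and a prime denotes $\partial_\xi$. We set
$$\Gamma=e^{-\pi/|b|},\qquad \Gamma_n=|b|^{-n}\Gamma,$$
both equal to zero at $b=0$.

### 4.1 The profile

For small $b\ne0$, let $Y=2/|b|$ and $q^2=1-b^2\xi^2/4$. Let $u=u_b$ solve $u''=q^2u$ with $u(0)=1$ and $u'(0)=0$. The function $\phi=\int_0^\xi q$ is concave on $[0,Y]$, and $\phi(Y)=\pi Y/4=\pi/(2|b|)$. Thus $\phi\ge\pi\xi/4$ there.

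**Lemma 1.** *On $[0,Y]$ one has $\cosh\phi\le u\le e^\xi$ and $0\le u'\le u$. On the whole line,*
$$|u|+\frac{|u'|}{1+|b\xi|}\le Cb^{-2}\Gamma^{-1/2}.\tag{12}$$

*Proof.* Since $(\cosh\phi)''\le q^2\cosh\phi$, Sturm comparison gives $u\ge\cosh\phi$. The ratio $r=u'/u$ solves $r'=q^2-r^2$, so $0\le r\le1$.

As $q$ decreases, $(u'+qu)'\le q(u'+qu)$, whence $u'\le e^\phi$. So $|u|+|u'|\le CY\Gamma^{-1/2}$ on $[0,Y]$, and by Gronwall's inequality also on $[0,Y+1]$. For $\xi\ge Y+1$, one has $|q^2|\ge|b|$, and $u^2+u'^2/|q^2|$ is nonincreasing. This gives (12). ∎

Let $X$ be the space of even real $C^2$ functions with norm $\max_{j\le2}\sup e^{|\xi|/2}|w^{(j)}|$.

**Lemma 2.** *There is a $C^1$ family $P_b\in X$, for small $|b|$, with $P_0=R$ and $\|\partial_bP_b\|_X\le C|b|$. For $b\ne0$, it is supported in $[-Y,Y]$ and satisfies $|P_b|+|P_b'|\le CY/u$ there. The error*
$$F_b=P_b''-q^2P_b+P_b^5$$
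*is supported in $Y-1\le|\xi|\le Y$. On that set, $|F_b|+|P_b|+|P_b'|\le C\Gamma^{1/2}$.*

*Proof.* Fix a smooth $\vartheta$ equal to 1 on $(-\infty,-1]$ and to 0 on $[0,\infty)$. For an even continuous $g$ with $|g|\le e^{-2|\xi|}$, define the even function
$$T_bg(\xi)=u(\xi)\int_\xi^\infty\frac{\vartheta(z-Y)\,I(z)}{u(z)^2}\,dz,\qquad I(z)=\int_0^zug,\qquad \xi\ge0.$$
For $b=0$, take $u=\cosh$ and $\vartheta=1$, so that $T_0=(1-\partial_\xi^2)^{-1}$. The function $w=T_bg$ satisfies
$$w'=rw-\vartheta I/u,\qquad -w''+q^2w=\vartheta g+\vartheta'I/u.\tag{13}$$
By Lemma 1, $|I|\le1$ and $|w|\le C\int_\xi^Yu^{-1}\le Ce^{-\pi\xi/4}$. By (13), the same decay holds for $w'$ and $w''$.

The Riccati equation gives $\partial_{b^2}r=-\frac14u^{-2}\int_0^\xi z^2u^2$. Hence $|\partial_{b^2}r|\le\xi^3$ and $|\partial_{b^2}\log u|\le\xi^4$. Also $|\partial_{b^2}\vartheta(z-Y)|\le C(1+z)^3$, and likewise for $\vartheta'$. Differentiation in $b^2$ thus costs only polynomial factors, which are absorbed because $\pi/4>1/2$. So $T_b$ is a $C^1$ family of operators into $X$, with $\|\partial_bT_b\|\le C|b|$.

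We solve $P=T_b(P^5)$ near $(b,P)=(0,R)$ by the implicit function theorem. The linearization $1-5T_0R^4$ is a compact perturbation of the identity on $X$. It is injective because $\mathcal L_+$ has no even kernel. The remaining claims follow from (13), from $|P_b|\le C\int_\xi^Yu^{-1}$, and from $u\ge c\Gamma^{-1/2}$ on $[Y-1,Y]$. ∎

Put $R_b=P_be^{-ib\xi^2/4}$ and $F=F_be^{-ib\xi^2/4}$. Let
$$\mathcal A_bw=w''-w+ib\Lambda w+df(R_b)w,$$
which is symmetric for $\langle\cdot,\cdot\rangle$. Then
$$R_b''-R_b+ib\Lambda R_b+f(R_b)=F,\qquad \mathcal A_b\Lambda R_b=2R_b-2ib\Lambda R_b+(\Lambda+2)F.\tag{14}$$
The second identity follows from the first by differentiating along dilations.

Pairing the first identity with $\Lambda R_b$ gives $H(R_b)=-\langle F,\Lambda R_b\rangle=O(\Gamma_1)$. Pairing it with $\partial_bR_b$ shows that $D(b)=M(R_b)+H(R_b)$ satisfies
$$\frac{dD}{db}=2bN_b+O(\Gamma^{1/2}),\qquad N_b:=\langle\partial_bR_b,i\Lambda R_b\rangle=N+O(b^2).\tag{15}$$
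In particular, $D(b)=M_c+Nb^2+O(b^4)$.

### 4.2 Modulation and local virial estimate

Let $\mathcal T$ be the set of nonzero even functions with $M\le M_c+\alpha$ and $H\le\alpha\|\psi_x\|_{L^2}^2$. By (A) and the implicit function theorem, each $\psi\in\mathcal T$ has a unique decomposition, continuous in $\psi$,
$$\psi=L^{-1/2}e^{i\gamma}v(x/L),\qquad v=R_b+\varepsilon,\qquad |b|+\|\varepsilon\|_{H^1}\le\kappa,$$
$$\langle\varepsilon,\xi^2R\rangle=\langle\varepsilon,i\Lambda R_b\rangle=\langle\varepsilon,i\Lambda^2R\rangle=0.\tag{16}$$
Here $\kappa\to0$ as $\alpha\to0$. The Jacobian is triangular, with diagonal entries $4N$, $N$ and $\|\Lambda R\|_{L^2}^2$ up to sign.

Along a solution the parameters are $C^1$. Define
$$\tau_t=L^{-2},\qquad \sigma=\frac{L_\tau}L+b,\qquad \theta=\gamma_\tau-1,\qquad h=H(v)=L^2H(\psi),\qquad \mathcal E=\mathcal E(\varepsilon).$$
Since $\|v'\|_{L^2}>1$, the solution stays in $\mathcal T$ as long as $h\le\alpha$. Equations (2) and (8) become
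$$v_\tau=i\big(v''-v+f(v)\big)+(\sigma-b)\Lambda v-i\theta v-\delta f(v),\tag{17}$$
$$h_\tau=2(\sigma-b)h+2\delta K(v).\tag{18}$$
Both $K(v)$ and $\int|v|^6$ equal $\mu+O(b^2+\mathcal E^{1/2})$. We abbreviate
$$\omega=\delta+\Gamma^{1/2},\qquad \mathcal X=h^2+\delta^2+\Gamma_2,\qquad \mathcal V=N_bb_\tau+h+\delta\langle f(R_b),i\Lambda R_b\rangle.$$
The last term of $\mathcal V$ is $O(\delta|b|)$.

**Lemma 3.** *For small $\alpha$ and $\delta\ge0$,*
$$|\sigma|\le C(\mathcal E+|b|\mathcal E^{1/2}+\omega),\qquad |\theta|\le C(\mathcal E^{1/2}+\omega),\qquad |b_\tau|\le C(|h|+\mathcal E+\delta+\Gamma_2),\tag{19}$$
$$c\,\mathcal E-C\mathcal X\le\mathcal V\le C(\mathcal E+\mathcal X).\tag{20}$$

*Proof.* Let $\mathcal R=f(v)-f(R_b)-df(R_b)\varepsilon$. Then
$$\varepsilon_\tau+b_\tau\partial_bR_b=i(F+\mathcal A_b\varepsilon+\mathcal R)+\sigma\Lambda v-i\theta v-\delta f(v).$$
Differentiate (16). The matrix in front of $(\sigma,b_\tau,\theta)$ is close to the Jacobian above, so
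$$|\sigma|+|b_\tau|+|\theta|\le C(\mathcal E^{1/2}+\omega).$$

In the pairing with $\xi^2R$, the terms containing $b_\tau$ and $\theta$ carry a factor $O(|b|+\mathcal E^{1/2})$. The linear term is $O(|b|\mathcal E^{1/2})$, because $\mathcal A_0(i\xi^2R)=4i\Lambda R$. This proves the bound on $\sigma$. The pairing with $i\Lambda^2R$ gives
$$\theta\|\Lambda R\|_{L^2}^2=\langle\varepsilon_1,\mathcal L_+\Lambda^2R\rangle+O(|b_\tau|+\kappa\mathcal E^{1/2}+\omega).$$

By (14) and (16), the pairing with $i\Lambda R_b$ gives the exact identity
$$\begin{aligned}b_\tau\big(N_b-\langle\varepsilon,i\Lambda\partial_bR_b\rangle\big)={}&2\langle\varepsilon,R_b\rangle+\langle\mathcal R,\Lambda R_b\rangle-\theta\langle\varepsilon,\Lambda R_b\rangle-\sigma\langle\varepsilon,i\Lambda^2R_b\rangle\\&+\langle F,\Lambda R_b\rangle+\langle\varepsilon,(\Lambda+2)F\rangle-\delta\langle f(v),i\Lambda R_b\rangle.\end{aligned}$$
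The two terms with $F$ are $O(\Gamma_2+\Gamma_2^{1/2}\mathcal E^{1/2})$, after moving $\Lambda$ onto $\varepsilon$. Moreover,
$$\langle\mathcal R,\Lambda R_b\rangle=\int(10\varepsilon_1^2+2\varepsilon_2^2)R^3\Lambda R+O(\kappa\mathcal E).$$
Expanding the Hamiltonian with (14) and (16) gives
$$h=-2\langle\varepsilon,R_b\rangle+\int\big(|\varepsilon'|^2-R^4(5\varepsilon_1^2+\varepsilon_2^2)\big)+O\big(\kappa\mathcal E+\Gamma_2^{1/2}\mathcal E^{1/2}+\Gamma_2\big).\tag{21}$$
Adding these relations, we find
$$\mathcal V=\mathcal H(\varepsilon)-\frac{\langle\varepsilon_1,\mathcal L_+\Lambda^2R\rangle\langle\varepsilon_1,\Lambda R\rangle}{\|\Lambda R\|_{L^2}^2}+O\big(\kappa\mathcal E+(|b_\tau|+\delta+\Gamma_2^{1/2})\mathcal E^{1/2}+\Gamma_2\big).$$
This proves the bound on $b_\tau$, and then the upper bound in (20).

For the lower bound, write $\varepsilon=w+p\Lambda R$ with $\langle w,\Lambda R\rangle=0$. On real parts, $\mathcal H$ is the form of the operator $\frac12[\mathcal L_+,\Lambda]$. Since $\mathcal L_+\Lambda R=-2R$,
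$$\mathcal H(\varepsilon)=\mathcal H(w)+p\langle w_1,\mathcal L_+\Lambda^2R\rangle+2p^2\|\Lambda R\|_{L^2}^2,\qquad \langle\Lambda R,\mathcal L_+\Lambda^2R\rangle=2\|\Lambda R\|_{L^2}^2.$$
The quadratic part of $\mathcal V$ is therefore exactly $\mathcal H(w)$.

The first condition in (16) gives $4Np=\langle w,\xi^2R\rangle$, so $\mathcal E\le C\mathcal E(w)$. Also $\langle w,i\Lambda R\rangle=O(\kappa\mathcal E^{1/2})$, and (21) gives
$$\langle w,R\rangle^2=\langle\varepsilon,R\rangle^2\le C(\kappa\mathcal E+\mathcal X).\tag{22}$$
Projecting out these two directions, we obtain the lower bound from (C) and Young's inequality. ∎

### 4.3 Local mass

Fix a smooth even $\chi$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$, with $\chi'<0$ on $(1,2)$. For a radius $A(\tau)\ge\min(2/|b|,1/\delta)$, put $\chi_A=\chi(\xi/A)$ and
$$m=\int\chi_A|v|^2,\qquad \mathcal N=\int\big(|\varepsilon'|^2+\chi_A|\varepsilon|^2\big),\qquad J=m+h-D(b).$$
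By (10), $c\mathcal E\le\mathcal N\le CA^2\mathcal E$. The continuity equation gives $m_\tau=\Phi-2\delta\int\chi_A|v|^6$, with the flux
$$\Phi=\frac2A\int\chi'\Big(\frac\xi A\Big)\operatorname{Im}(\bar vv')-\Big(b-\sigma-\frac{A_\tau}A\Big)\int\Big|\frac\xi A\chi'\Big(\frac\xi A\Big)\Big|\,|v|^2.\tag{23}$$

**Lemma 4.** *There is an absolute constant $B_0$ such that*
$$c\,\mathcal N+\frac9{10}\int_{|\xi|\ge B_0}|\varepsilon'|^2-C\mathcal X\le J\le C(\mathcal N+\mathcal X),\tag{24}$$
$$|J_\tau-\Phi+2b\mathcal V|\le C\big[\,|h|\mathcal E+(|bh|+\omega)\mathcal E^{1/2}+\omega(|h|+\omega)\big].\tag{25}$$

*Proof.* The tail of $R_b$ beyond $A$ is either zero or $O(\delta^2)$. By (21), the linear terms in $J$ cancel:
$$J=\mathcal N-\int R^4(5\varepsilon_1^2+\varepsilon_2^2)+O\big(\kappa\mathcal E+\Gamma_2^{1/2}\mathcal E^{1/2}+\mathcal X\big).$$
This gives the upper bound. Let $\zeta=\chi(2\xi/B_0)$. The quadratic part of $J$ equals the form in (B) evaluated at $\zeta\varepsilon$, plus
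$$\int(1-\zeta^2)|\varepsilon'|^2+\int(\chi_A-\zeta^2)|\varepsilon|^2+O(B_0^{-2}\mathcal N).$$
For large $B_0$, the lower bound follows from (B), (16) and (22).

When we differentiate $J$ using (15) and (18), the terms $2bh$ cancel. What remains is
$$J_\tau=\Phi-2b\mathcal V+2\sigma h+2\delta\Big[K(v)-\int\chi_A|v|^6+b\langle f(R_b),i\Lambda R_b\rangle\Big]+O(\Gamma^{1/2}|b_\tau|).$$
At $\varepsilon=0$ the bracket equals $\langle F,f(R_b)\rangle+O(\delta^2)$, by (14). Hence it is $O(\mathcal E^{1/2}+\omega)$ in general, and (19) gives (25). ∎

## 5. Blowup dynamics

### 5.1 Trapping of the core

We first choose a starting time using the undamped solution. It stays in $\mathcal T$, and $-C\kappa\le h<0$. Since $|L_\tau/L|\le C$, its lifespan corresponds to $0\le\tau<\infty$. By (20),
$$b_\tau\ge c(|h|+\mathcal E)-C\Gamma_2.$$

Suppose that $b\le0$ for all $\tau$. Then (19) gives $(\log L)_\tau\ge|b|/2-C\mathcal E$. For a suitable constant $C'$, it follows that
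$$(\log L+C'b)_\tau\ge|h|=L^2|H(\psi_0)|.$$
So $L$ is bounded below and then tends to infinity, which contradicts $|h|\le C\kappa$.

Thus $b$ becomes positive. As $b$ is bounded, there is a time $t_0$ at which $b>0$ and $b_\tau\le\Gamma$. At this time
$$|h|+\mathcal E\le C\Gamma_2.\tag{26}$$

We return to the damped solution, and let $\tau_0$ correspond to $t_0$. For a large constant $\Theta$, let $\tau_1\le\infty$ be the first later time at which $b=\Theta\delta^{1/3}$. On $[\tau_0,\tau_1)$ we take
$$A=b^{-7},\qquad \mathcal F=\int|\chi'(\xi/A)|\,|v|^2.$$

**Proposition 5.** *There is an absolute constant $C_1$ such that, for small $\alpha$, large $\Theta$ and small $\delta$, the solution stays in $\mathcal T$ on $[\tau_0,\tau_1)$ and satisfies*
$$\frac{\mu\delta}{2b}-\Gamma_3\le h\le\frac{3\mu\delta}{2b},\qquad J+C_1\delta b\le C_1\delta+\Gamma_{17}.\tag{27}$$

*Proof.* For small $\delta$ the inequalities are strict at $\tau_0$. This follows from $h<0$, (24), (26) and continuity in $\delta$. While they hold, $h\le C\delta^{2/3}<\alpha$, so the solution stays in $\mathcal T$. Lemmas 3 and 4 then give
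$$\mathcal N\le C(C_1\delta+\Gamma_{17}),\qquad |b_\tau|\le C\Big(\frac\delta b+\Gamma_{17}\Big),\qquad |\sigma|+\frac{|b_\tau|}b\le\epsilon b.\tag{28}$$
Here $\epsilon$ is as small as we wish when $\alpha$ is small and $\Theta$ is large. We show that neither bound in (27) can be reached.

*The bounds on $h$.* By (18) and (28), the function $g=h-\mu\delta/b$ obeys
$$g_\tau=-2(b-\sigma)g+O(\epsilon\delta).$$
At $g=\mu\delta/(2b)$, this gives $g_\tau\le-c\delta$, while the barrier moves at speed $O(\epsilon\delta)$. At $g=-\mu\delta/(2b)-\Gamma_3$, it gives $g_\tau\ge c(\delta+\Gamma_2)$, while the barrier moves at speed $O(\epsilon(\delta+\Gamma_2))$. So these bounds stay strict.

*The bound on $J$.* We have $v=\varepsilon$ for $|\xi|\ge A$. Hence (23) and Young's inequality give
$$\Phi\le-\frac b4\mathcal F+Cb^{13}\mathcal E.\tag{29}$$
Since $|bh|\le C\omega$, the estimates (20) and (25) yield
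$$J_\tau\le-cb\,\mathcal E+C_0b^{-1}(\delta^2+\Gamma),$$
where $C_0$ does not depend on $C_1$. The lower bound on $h$ and (20) give
$$b_\tau\le-\frac{c\delta}b+C(\mathcal E+\Gamma_3).\tag{30}$$
Choose $C_1$ with $cC_1\ge C_0+1$, for the constant $c$ of (30). Using $\delta\le b^3$, we obtain
$$(J+C_1\delta b)_\tau\le-cb\,\mathcal E+C\Gamma_1-\frac{\delta^2}b.\tag{31}$$

If equality held in the bound on $J$, then (24) would give $\mathcal N\ge c\Gamma_{17}$. Hence $\mathcal E\ge cA^{-2}\Gamma_{17}=c\Gamma_3$, and the right side of (31) would be at most $-c(\Gamma_2+\delta^2/b)$. On the other hand,
$$|(\Gamma_{17})_\tau|\le C\Gamma_{19}\Big(\frac\delta b+\Gamma_{17}\Big)\le\epsilon\Big(\Gamma_2+\frac{\delta^2}b\Big).$$
So equality is never reached. ∎

### 5.2 Tunneling

Define $b_\pm$ by $b_+^{14}\Gamma(b_+)=\delta$ and $\Gamma_{17}(b_-)=\delta$. Then $b_-<b_+$, and
$$b_\pm=\frac\pi\ell\Big(1+O\Big(\frac{\log\ell}\ell\Big)\Big).$$

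**Lemma 6.** *Suppose that $\bar b=b(\bar\tau)\ge b_-$ at some $\bar\tau\in[\tau_0,\tau_1)$, and put $T=\bar b^{-23}$. Then $|b-\bar b|\le\Gamma(\bar b)^{1/2}$ on $[\bar\tau,\bar\tau+T]$, and*
$$m(\bar\tau+T)-m(\bar\tau)\le-cT\big(\delta+\bar b^{10}\Gamma(\bar b)\big).\tag{32}$$

*Proof.* In this proof $\Gamma$, $\Gamma_n$, $u$ and $\bar A=\bar b^{-7}$ are evaluated at $\bar b$. We have $\delta\le\Gamma_{17}$. By (28), $|b_\tau|\le C\Gamma_{18}$ as long as $|b-\bar b|\le\bar b^2$, which proves the first claim. In particular, the whole interval precedes $\tau_1$.

Put $\tilde\varepsilon=v-R_{\bar b}$. Then $\mathcal E(\tilde\varepsilon)\le C\Gamma_{17}$ and
$$|\sigma|+|\theta|+|b-\bar b|+\delta\le C\Gamma_{17}^{1/2}.$$

We test the equation against the growing linear solution $U=ue^{-i\bar b\xi^2/4}$, which satisfies $U''-U+i\bar b\Lambda U=0$. Let $\zeta$ be a smooth cutoff equal to 1 for $|\xi|\le5\bar A/4$ and to 0 for $|\xi|\ge7\bar A/4$. By (17), the quantity $W=\langle v,i\zeta U\rangle$ obeys
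$$\begin{aligned}W_\tau={}&\langle f(v),\zeta U\rangle+\big\langle v,(\zeta''u+2\zeta'u')e^{-i\bar b\xi^2/4}\big\rangle\\&+(\sigma+\bar b-b)\langle\Lambda v,i\zeta U\rangle-\theta\langle v,\zeta U\rangle-\delta\langle f(v),i\zeta U\rangle.\end{aligned}$$

Lemma 2, (10) and (12) give
$$\int(|v|+|\Lambda v|)\,\zeta|u|\le C\bar b^{-3}+C\bar b^{-2}\Gamma^{-1/2}\bar A^{3/2}\Gamma_{17}^{1/2}\le C\bar b^{-21}.$$
So $|W|\le C\bar b^{-21}$, and the second line in the formula for $W_\tau$ is exponentially small in $1/\bar b$.

The first term equals $\int P_{\bar b}^5u$, up to a constant times
$$\int\big(|P_{\bar b}|^4|\tilde\varepsilon|+|\tilde\varepsilon|^5\big)\zeta|u|\le C\Gamma_{17}^{1/2}+C(\bar A\Gamma_{17})^2\bar b^{-21}.$$
Since $1\le u\le e^{|\xi|}$ on the support of $P_{\bar b}$, and $\|P_{\bar b}-R\|_X\le C\bar b^2$, we have $\int P_{\bar b}^5u\ge c$.

On the support of $\zeta'$ we have $|\chi'(\xi/A)|\ge c$. By (12), the second term is at most $C\bar b^{-1}\bar A^{1/2}\Gamma^{-1/2}\mathcal F^{1/2}$ in modulus. Therefore
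$$W_\tau\ge c-C\bar b^{-9/2}\Gamma^{-1/2}\mathcal F^{1/2}.$$
Integrate over the interval, using $|W|\ll T$ and the Cauchy–Schwarz inequality. This gives
$$\int\mathcal F\,d\tau\ge cT\bar b^9\Gamma.$$

Integrating (31), with $|J|\le C\Gamma_{17}$, gives $\int\mathcal E\,d\tau\le CT\Gamma_2$. By (29),
$$\int\Phi\,d\tau\le-cT\bar b^{10}\Gamma+CT\bar b^{11}\Gamma.$$
The damping term in $m_\tau$ is at most $-\mu\delta$, and (32) follows. ∎

Apply Lemma 6 on consecutive intervals, starting at $\tau_0$, for as long as the initial value satisfies $\bar b\ge b_-$. The mass $m$ drops on every interval, and its total drop is bounded. There are two kinds of interval.

- If $\bar b\ge b_+$, the rate in (32) is at least $cb_+^{-4}\delta$. These intervals have total length at most $C/(\delta\ell^4)$.
- If $b_-\le\bar b<b_+$, the rate is at least $c\delta$. At the endpoints, $m=D(b)+J-h=M_c+Nb^2+O(b^4)$ lies in a fixed range of length $C\ell^{-3}\log\ell$. These intervals have total length at most $C\log\ell/(\delta\ell^3)$.

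The procedure therefore stops at a time $\tau_-$ with $b(\tau_-)<b_-$ and $b(\tau_-)=b_-(1+O(\ell^{-2}))$. Since $0\le-L_\tau/L\le2b$,
$$\tau_--\tau_0\le\frac{C\log\ell}{\delta\ell^3},\qquad 0\le\log\frac{L(\tau_0)}{L(\tau_-)}\le\frac{C\log\ell}{\delta\ell^4}.\tag{33}$$

### 5.3 The damping-dominated stage

While $b\le b_-$, we have $\Gamma_{17}\le\delta$, so $\mathcal N\le C\delta$ by (28). Then (30) gives $b_\tau\le-c\delta/b$. Thus $b$ decreases after $\tau_-$, and $\tau_1$ is finite. On $[\tau_-,\tau_1]$, Lemma 3 and (18) give
$$Nb_\tau=-h+O(\delta),\qquad h_\tau=-2bh+2\mu\delta+O(\delta b^2+\delta^{3/2}),\qquad \sigma=O(b\delta^{1/2}).\tag{34}$$
Consequently, $\beta=b^2-h/N$ satisfies the reduced equation
$$\beta_\tau=-c_d\delta\,\big(1+O(b)\big).$$

Moreover, $\beta>0$, $|b-\sqrt\beta|\le C\delta^{1/3}$, $\beta(\tau_1)=O(\delta^{2/3})$ and $\beta(\tau_-)=\pi^2\ell^{-2}(1+O(\log\ell/\ell))$. Integration in $\beta$ gives $\tau_1-\tau_-$ and $\int b\,d\tau$. Together with (33), we obtain
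$$2\delta\int_{\tau_0}^{\tau_1}\!\!\int|v|^6=\frac{N\pi^2}{\ell^2}\Big(1+O\Big(\frac{\log\ell}\ell\Big)\Big),\qquad \log\frac1{L(\tau_1)}=\frac{2\pi^3}{3c_d\delta\ell^3}\Big(1+O\Big(\frac{\log\ell}\ell\Big)\Big).\tag{35}$$

We also record that
$$t(\tau_1)\to T_c.\tag{36}$$
Indeed, (28) gives $(L^2/b)_\tau\le-L^2$ and $b\ge1/(\tau+C)$ on $[\tau_0,\tau_1]$, with $C$ depending only on $\psi_0$. Hence
$$0\le t(\tau_1)-t(\tau)\le L^2/b\le C/\tau.$$
For fixed $\tau$, the time $t(\tau)$ converges to its undamped value. That value tends to $T_c$ as $\tau\to\infty$, which proves (36).

## 6. Arrest of the collapse

After $\tau_1$ we freeze the cutoff in physical space by taking $A=A(\tau_1)L(\tau_1)/L$. The second term of (23) then vanishes, so $|\Phi|\le C/A$. Note that $A(\tau_1)=\Theta^{-7}\delta^{-7/3}$.

Put
$$k=(c_d\delta)^{1/3},\qquad s=k(\tau-\tau_1),\qquad \hat b=b/k,\qquad \hat h=h/(Nk^2).$$
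Airy functions appear in the formal analysis of (11) in [6]. The next result derives the relevant one from (2).

**Proposition 7.** *Let $z=\bar z-s$, where $\bar z>z_0$ solves $-\mathrm{Ai}'(\bar z)/\mathrm{Ai}(\bar z)=\Theta c_d^{-1/3}$. Locally uniformly for $z>z_0$, one has $\mathcal N=O(\delta)$ and*
$$\frac{L(\tau_1)}L\to\frac{\mathrm{Ai}(z)}{\mathrm{Ai}(\bar z)},\qquad \hat b\to-\frac{\mathrm{Ai}'(z)}{\mathrm{Ai}(z)},\qquad \hat b^2-\hat h\to z.\tag{37}$$

*Proof.* Consider a bounded interval of $s\ge0$ on which $\hat b$ and $\hat h$ are bounded. We also assume for the moment that $L/L(\tau_1)$ is bounded above and below there. Constants may depend on these bounds. The solution stays in $\mathcal T$, and $|\Phi|\le C\delta^2$. By (20), (24) and (25),
$$|J_\tau|\le C\delta^{1/3}\mathcal N+C\delta^{5/3},\qquad \mathcal N\le C(J+\delta^{4/3}).$$
The interval has $\tau$-length $O(\delta^{-1/3})$, and $J(\tau_1)=O(\delta)$. Gronwall's inequality gives $\mathcal N\le C\delta$. Lemma 3 and (18) then yield
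$$\hat b_s=-\hat h+o(1),\qquad \hat h_s=-2\hat b\hat h+1+o(1),\qquad (\log L)_s=-\hat b+o(1).$$
By (34), the same equations hold on bounded intervals of $s\le0$, where $\hat b$ and $\hat h$ are bounded and $\hat b>0$.

A continuity argument now shows that, along subsequences, $(\hat b,\hat h,L/L(\tau_1))$ converges to a solution of the limiting system on its whole maximal interval. This interval contains $(-\infty,0]$.

For the limit, $(\hat b^2-\hat h)_s=-1$, so $z:=\hat b^2-\hat h$ equals a constant minus $s$. The function $Z=\lim L(\tau_1)/L$ satisfies $Z_s=\hat bZ$, hence $Z_{zz}=zZ$. Since $\hat b>0$ for $s\le0$, the function $Z$ stays bounded as $z\to+\infty$. It is therefore a multiple of $\mathrm{Ai}$.

Finally, $\mathrm{Ai}'^2-z\,\mathrm{Ai}^2=\int_z^\infty\mathrm{Ai}^2>0$. So $-\mathrm{Ai}'/\mathrm{Ai}$ increases from $-\infty$ to $+\infty$ on $(z_0,\infty)$. The value $\hat b(0)$ thus determines the limit uniquely. ∎

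For a large constant $\Theta'$, let $\tau_2$ be the first time at which $b=-\Theta'\delta^{1/3}$. Let $L_{\min}$ be the minimum of $L$ on $[\tau_1,\tau_2]$. By (37),
$$\frac{L_{\min}}{L(\tau_1)}\to\frac{\mathrm{Ai}(\bar z)}{\mathrm{Ai}(z_1)},\qquad \lim_{\Theta'\to\infty}\lim_{\delta\to0}\frac{H(\psi(\tau_2))\,L_{\min}^2}{Nk^2}=\frac{\mathrm{Ai}'(z_0)^2}{\mathrm{Ai}(z_1)^2}.\tag{38}$$
At $\tau_2$ the limiting value of $z$ lies in $(z_0,0)$, and $m=D(b)+J-h$. Hence, for $\delta$ small depending on $\Theta'$,
$$\mathcal N\le C_{\Theta'}\delta,\qquad |h-Nb^2|+|m-M_c|\le C\delta^{2/3}\qquad\text{at }\tau_2,\tag{39}$$
where the last constant does not depend on $\Theta'$.

## 7. Post-adiabatic dynamics

### 7.1 Expansion regime

For $b<0$ the term $-2b\mathcal V$ in (25) has the unfavorable sign. We control it by combining the Hamiltonian with a localized virial, an idea used in [13, 15]. Write $a=-b$.

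**Proposition 8.** *There is a small $\eta>0$ with the following property. For large $\Theta'$ and small $\delta$, the parameter $a$ increases after $\tau_2$ and reaches $\eta$ at a time $\tau_3$. On $[\tau_2,\tau_3]$, both $a_\tau$ and $h$ are comparable to $a^2$, the ratio $L/a$ is comparable to its initial value, and*
$$\mathcal N\le C_{\Theta'}\delta^{1/6}a^{5/2}+Ca^4,\qquad |m-M_c|\le C\delta^{2/3},\qquad 0\le\log\frac{H(\psi(\tau))}{H(\psi(\tau_2))}\le\frac C{\Theta'^3}.\tag{40}$$

*Proof.* Assume, as a bootstrap hypothesis, that $a\le\eta$ and
$$\mathcal N+|h-Na^2|\le\epsilon_1a^2,$$
for a small absolute constant $\epsilon_1$. This holds at $\tau_2$ by (39). We choose $\eta$ so that $2N\eta^2<\alpha$, which keeps the solution in $\mathcal T$.

Lemma 3 gives $0.99a^2\le a_\tau\le1.01a^2$ and $|\sigma|\le Ca^2$. In particular, $\delta\le a^3$ and $\tau-\tau_2\le2\delta^{-1/3}$. Since
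$$0\le(\log H)_\tau=\frac{2\delta K(v)}h\le\frac{C\delta}{a^2},$$
integration in $a$ proves the bound on $H$. The claim about $L/a$ follows from $L^2=h/H$. Hence $A\ge c_{\Theta'}\delta^{-2}$ and $|\Phi|\le a^5$. Then $|m_\tau|\le C\delta$, which proves the bound on $m$.

Fix a smooth, odd, compactly supported $\rho$ with $\rho(y)=y$ on $[-1,1]$ and $-\frac1{10}\le\rho'\le1$. With $B=a^{-1/2}$, define
$$\mathcal I=\operatorname{Im}\int B\rho(\xi/B)\,\bar vv'.$$
The tail of $R_b$ beyond $B$ is smaller than any power of $a$. Up to this tail, the term linear in $\varepsilon$ vanishes by the second condition in (16). Thus
$$\mathcal I=2Na+O(a^3+B\mathcal N).$$

The localized virial identity reads
$$\begin{aligned}\mathcal I_\tau={}&2\int\rho'\Big(|v'|^2-\frac13|v|^6\Big)-\frac1{2B^2}\int\rho'''|v|^2\\&+\Big(\frac{L_\tau}L+\frac{B_\tau}B\Big)\operatorname{Im}\int(B\rho-\xi\rho')\,\bar vv'-2\delta\operatorname{Im}\int B\rho\,|v|^4\bar vv',\end{aligned}$$
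where $\rho$ and its derivatives are evaluated at $\xi/B$. The last three terms are $O(a\mathcal N+a^4)$, $O(aB\mathcal N+a^4)$ and $O(\delta a)$. By (10),
$$\mathcal I_\tau=2h-2\int(1-\rho')|\varepsilon'|^2+O\big((\kappa+a^{1/2})\mathcal N+a^4\big).$$
Also, by (18) and (19),
$$(m+h)_\tau=2ah+O\big(a^2\mathcal N+a^3\mathcal N^{1/2}+a^5\big).$$

Now put
$$G=m+h-M_c-\frac{\mathcal I^2}{4N}+C_2a^4=J+C_2a^4+O(a^{1/2}\mathcal N+a^4).$$
For a large constant $C_2$, (24) gives
$$G\ge c\,\mathcal N+\frac9{10}\int_{|\xi|\ge B_0}|\varepsilon'|^2.$$
The terms $2ah$ cancel in $G_\tau$. For any fixed $\epsilon>0$, and for small $\alpha$ and $\eta$, we are left with
$$G_\tau\le\frac{11}5a\int_{|\xi|\ge B_0}|\varepsilon'|^2+\epsilon a\mathcal N+C_\epsilon a^5.$$
Taking $\epsilon$ small gives $G_\tau\le\frac{22}9aG+Ca^5$, and hence
$$\frac{dG}{da}\le\frac{5G}{2a}+Ca^3.$$
Since $G(\tau_2)\le C_{\Theta'}\delta$, we conclude that $G\le C_{\Theta'}\delta^{1/6}a^{5/2}+Ca^4$. This proves the bound on $\mathcal N$.

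Finally, $h-Na^2=J-(m-M_c)+O(a^4)$, and $|m-M_c|\le Ca^2/\Theta'^2$. The bootstrap hypothesis is thus strictly improved if $\eta$ is small, $\Theta'$ is large and $\delta$ is small. ∎

The time $\tau_3$ does not depend on $\Theta'$. Write $t_3=t(\tau_3)$ and $L_3=L(\tau_3)$. Letting $\Theta'\to\infty$ in (38) and (40), we get
$$\Big(\frac{H(\psi(t_3))}N\Big)^{1/2}=\frac{\mathrm{Ai}'(z_0)}{\mathrm{Ai}(z_1)}\,\frac{k}{L_{\min}}\,\big(1+o(1)\big).\tag{41}$$
In particular, $L_3$ is comparable to $\eta\delta^{-1/3}L_{\min}$. From now on $\Theta'$ is fixed.

### 7.2 Persistence of the universal profile

It suffices to prove (6) along a subsequence of an arbitrary sequence $\delta_n\to0$. Consider the rescaled solutions
$$\psi_n(x,t)=L_3^{1/2}e^{-i\gamma(\tau_3)}\psi(L_3x,\,t_3+L_3^2t).$$

*Backward in time.* By Proposition 8, $dt/da$ is comparable to $\eta^{-2}$ in these variables. Along a subsequence, the time corresponding to $\tau_2$ thus converges to some $-T_*$, where $T_*$ is comparable to $1/\eta$.

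On compact subintervals of $(-T_*,0]$, the functions $\psi_n$ are bounded in $H^1$. They converge weakly at each time, along a further subsequence, to an even $H^1$ solution $\psi_*$ of the undamped equation. The decomposition (16) passes to the limit, with width comparable to $\eta(t+T_*)$. Hence $\psi_*$ blows up backward at $-T_*$. By (40), $M(\psi_*)\le\lim m(\tau_3)=M_c$. Therefore (D) gives
$$\psi_*=e^{i\gamma_*}S_{V_*}(t+T_*).$$

No Hamiltonian is lost in this limit. Indeed, fix $t\in(-T_*,0)$. By (8), $H(\psi_n(t))-H(\psi_n(0))\to0$. In the expansion of $h$, weak convergence affects only the terms that are at least quadratic in $\varepsilon$. These are $O(a^4)$ in the limit by (40), whereas $h$ is comparable to $a^2$. So
$$H(\psi_*)=\big(1+O(a^2)\big)\lim H(\psi_n(0)).$$
Letting $t\to-T_*$, so that $a\to0$, we obtain
$$NV_*^2=\lim L_3^2H(\psi(t_3)).\tag{42}$$

*Forward in time.* Let $w_n$ solve the undamped equation with datum $\psi_n(0)-\psi_*(0)$. This datum tends weakly to zero in $H^1$. Its mass is $M(\psi(t_3))-M_c+o(1)\le2\alpha$. By small data theory, $w_n$ is global and bounded in $L^6_{x,t}\cap L^\infty_tH^1_x$. It tends to zero locally uniformly in $(x,t)$.

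Since $\psi_*\in L^6(\mathbb R\times[0,\infty))$, approximation of $\psi_*$ by compactly supported functions gives
$$\big\||\psi_*|^4w_n\big\|_{L^{6/5}_{x,t}}+\big\|\psi_*|w_n|^4\big\|_{L^{6/5}_{x,t}}\to0.$$
Thus $\psi_*+w_n$ solves (2) for $t\ge0$, up to an error that tends to zero in $L^{6/5}_{x,t}$.

Split $[0,\infty)$ into a bounded number of intervals on which $\psi_*+w_n$ has small $L^6_{x,t}$ norm. The Strichartz estimate on each of them in turn gives
$$\|\psi_n-\psi_*-w_n\|_{L^\infty_tL^2_x\cap L^6_{x,t}}\to0\qquad\text{on }[0,\infty).\tag{43}$$

Undo the scaling, and set
$$V_\delta=V_*/L_3,\qquad t_\delta=t_3-L_3^2T_*.$$
Since $V_*$ is comparable to $\eta$, we have $T_*<V_*^{-2}$ for small $\eta$. Hence $t_\delta+V_\delta^{-2}>t_3$, and (43) gives (6). It also shows that the $L^6_{x,t}$ norm of $\psi$ on $[t_3,\infty)$ is bounded as $\delta\to0$.

### 7.3 Wave-dissipation, wave-maximum and radiation of the critical mass

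We can now finish the proof of the Theorem.

*Proof of (i).* The mass dissipated before $t_0$ and after $t_3$ is $O(\delta)$. The mass dissipated on $[\tau_1,\tau_3]$ is $O(\delta^{2/3})$. So (4) follows from (35) and (9).

*Proof of (ii).* On $[\tau_1,\tau_2]$ we have $\|v\|_{L^\infty}^2\to R(0)^2=\sqrt3$ uniformly. On the rest of $[\tau_0,\tau_3]$ we have $\|v\|_{L^\infty}^2\le2$. There also $L\ge2L_{\min}$, if $\Theta$ and $\Theta'$ are large.

Before $t_0$ the solution is bounded uniformly in $\delta$. After $t_3$, the uniform $L^6_{x,t}$ bound gives
$$\|\psi\|_{L^\infty}^2\le C\|\psi_x\|_{L^2}\le C_\eta/L_3=o(1/L_{\min}).$$
Therefore
$$|\psi|^2_{\max}=\frac{\sqrt3+o(1)}{L_{\min}}.\tag{44}$$
Now (5) follows from (35) and (38), because $2\pi^3/(3c_d)=\pi^5/288$.

*Proof of (iii).* We have already proved (6). Formula (7) follows from (41), (42) and (44). Part (i) gives $M(w_\delta)\to M(\psi_0)-M_c$. Finally, $|t_\delta-t(\tau_1)|\le C_\eta L_{\min}^2/\delta\to0$, so $t_\delta\to T_c$ by (36). ∎

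At any fixed time $t>T_c$, the core in (6) has width $V_\delta(t-t_\delta)$, and
$$\log V_\delta\sim\frac{\pi^5}{288\,\delta\ell^3}.$$
Hence every region $|x|\le r_\delta$ with $r_\delta=o(V_\delta)$ contains at most the mass $M(\psi_0)-M_c+o(1)$. This is the instantaneous radiation conjectured in [3], together with its speed.

The core also satisfies $\int_{T/V^2}^\infty\int|S_V|^6\,dx\,dt=\mu/T$. It thus evolves almost linearly once $t-t_\delta\gg V_\delta^{-2}$, while keeping the shape $R$. This agrees with the persistence of the universal profile observed in [3] during the quasi-linear regime.

## 8. Conclusion

For even data with negative Hamiltonian near the critical mass, we have followed the weakly damped solution through the collapse, its arrest and the subsequent expansion. The tunneling exponent fixes the value $b\approx\pi/\ell$ at which damping takes over. This is why the laws (4), (5) and (7) are universal.

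The dissipated mass vanishes with $\delta$, as suggested in [3], but only logarithmically. In particular, no power law holds asymptotically in this class. The logarithm of the maximal intensity has the predicted exponent $-1$, corrected by the factor $\ell^{-3}$.

This correction offers an explanation for the discrepancy reported in [3]. The local exponent of $\delta^{-1}\ell^{-3}$ is $-1+3/\ell$. It lies between about $-0.35$ and $-0.61$ in the range $5\times10^{-4}\le\delta\le10^{-2}$ used there, where the fitted value was $-0.41$. The comparison is only indicative, since those values of $\delta$ are far from the asymptotic regime.

Data without parity, large excess mass and periodic domains, where the radiated mass returns, are not treated here.
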